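\documentclass[12pt,leqno,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
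\newcommand{\cP}{{\mathcal P}}

\begin{document}

\title[The real cycle of a critical point]{The real cycle of a critical point and Arnold's problem on the singularity index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cycle defined by $\bR^n$ in the complex Milnor fibre of a real isolated singularity is always a distinguished vanishing cycle. We deduce Arnold's conjectured lower bound $1/2$ for the singularity index at every smooth critical point of positive even corank whose cubic form vanishes on the kernel of the Hessian.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:(\bR^n,0)\to(\bR,0)$, $n\ge2$, be a real analytic germ whose complexification has an isolated critical point. Malgrange \cite{Ma} showed that the asymptotics of the oscillatory integrals $\int e^{i\tau f}\varphi\,dx$ are governed by the periods of one homology class $\delta$ of the complex Milnor fibre, see also \cite[\S 11]{AGV}. One obtains this \emph{real cycle} by pushing a small real sphere into the region $\Im f>0$.

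The position of $\delta$ in the Milnor lattice is much less understood. Jeddi \cite{Je} proved Palamodov's conjecture, which amounts to $\delta\neq0$. Barlet \cite{Ba} constructed such cycles in a more general setting and showed how their spectral decomposition controls the asymptotic expansions. After a Morsification one may expand $\delta$ in a basis of vanishing cycles, as in Pham's saddle point method \cite{Ph}. The coefficients of the non-real saddles are then global intersection numbers, which one usually has to find case by case, cf.\ the recent work \cite{CF}.

\medskip

We prove here that $\delta$ is itself a vanishing cycle, and even a member of a distinguished basis, for every $f$ and in every dimension (Theorem \ref{t:main}). More precisely, we exhibit Morsifications for which all the above coefficients vanish except one. It follows for instance that the two real Milnor fibres of a degenerate singularity are never both null-homologous in their complexifications, modulo any prime (Corollary \ref{c:petrovskii}).

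\medskip

Our main application concerns the \emph{singularity index} $\beta$, which measures how much slower than $\tau^{-n/2}$ the integrals decay. Arnold \cite{Ar1,Ar2} found that $\beta=\frac12-\frac1h$ at a simple critical point with Coxeter number $h$, and he expected that $\beta\ge\frac12$ at all the other critical points. The difficulty is to exclude cancellations. Volume estimates for the sets $\{|f|\le t\}$ do this only for decay rates up to $\tau^{-1}$, which is insufficient in high corank. The results based on Newton polyhedra \cite{Va1}, \cite[\S 6]{AGV} require non-degeneracy.

We prove the bound $\beta\ge\frac12$ at all critical points of positive even corank whose cubic form vanishes on the kernel of the Hessian (Theorem \ref{t:arnold}). The phase need only be $C^\infty$, and the critical point need not be isolated. We do not settle Arnold's conjecture in full: our argument covers neither odd corank nor a non-zero cubic form, see Remark \ref{r:limits}.

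\medskip

The proofs of both theorems compare the phase with an auxiliary function along the set where their differentials are collinear. This technique is due to Milnor \cite{Mi}. We combine it with a homological version of the Phragm\'en-Lindel\"of principle, with L\^e's carousel \cite{Le}, and with the Hodge theory of Steenbrink and Varchenko \cite{St,Va2}.

\section{The real cycle}

\subsection{Admissible germs}

We call a holomorphic germ $g:(\bC^n,0)\to(\bC,0)$, $n\ge2$, \emph{admissible} if it has an isolated critical point at $0$ and $\Re g\ge0$ on $\bR^n$. The main case is $g=-if$, where $f$ is real.

Let $B$ be a closed Milnor ball for $g$. Let $D\subset\bC$ be a closed disc at $0$, of radius $\eta$ so small that the fibres of $g$ over $D$ are transversal to $\partial B$. We set
\[
X:=B\cap g^{-1}(D),\qquad F:=B\cap g^{-1}(\eta).
\]
We denote by $\mu$ the Milnor number, by $\langle\cdot,\cdot\rangle$ the intersection form on $H_{n-1}(F)=H_{n-1}(F;\bZ)$, and by $M$ the monodromy.

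Write $\nabla g=(\partial g/\partial z_1,\ldots,\partial g/\partial z_n)$. For small $\kappa,r>0$ we consider the oriented embedded disc
\begin{equation}\label{eq:gamma}
\Gamma:=\{x+\kappa\,\overline{\nabla g(x)}\ \mid\ x\in\bR^n,\ |x|\le r\}\subset\operatorname{int}X .
\end{equation}
By Taylor's formula,
\[
g\bigl(x+\kappa\overline{\nabla g(x)}\bigr)=g(x)+\kappa(1+O(\kappa))\,|\nabla g(x)|^2,
\]
hence $\Re g>0$ on $\Gamma\setminus\{0\}$.

\begin{definition}\label{d:real}
The \emph{real cycle} of $g$ is the class
\[
\delta:=[\partial\Gamma]\in H_{n-1}(X\cap\{\Re g>0\})\cong H_{n-1}(F).
\]
It does not depend on the small numbers $\kappa$ and $r$. The real cycle of a real germ $f$ is that of $g=-if$.
\end{definition}

\subsection{Oscillatory integrals and periods}\label{ss:periods}

We write $I_f(\tau,\varphi):=\int_{\bR^n}e^{i\tau f}\varphi\,dx$ and let $\tau\to+\infty$. We shall use the following classical result.

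\smallskip
\noindent\cite{Ma}, \cite[\S\S 10, 11]{AGV}
\emph{Let $f$ be a real analytic germ with an isolated complex critical point, and let $g=-if$. Let $\omega=a(z)\,dz_1\wedge\cdots\wedge dz_n$ be a holomorphic germ, and let $\chi\in C_c^\infty(\bR^n)$ have small support and be equal to $1$ near $0$. Then, for small $t_0>0$,
\[
I_f(\tau,a\chi)=\int_0^{t_0}e^{-\tau t}\Bigl(\int_{\delta(t)}\frac{\omega}{dg}\Bigr)dt+O(\tau^{-\infty}),
\]
where $\delta(t)$ is the transport of $\delta$ to the fibre $g=t$. The inner integral is a convergent series in the monomials $t^\alpha(\log t)^j$, with $\alpha>-1$ rational and $0\le j<n$.}
\smallskip

In particular, if $I_f(\tau,a\chi)=O(\tau^{-b})$, then only exponents $\alpha\ge b-1$ occur in this series.

\section{The real cycle as a vanishing cycle}

\begin{problem}\label{p:position}
Which element of the Milnor lattice is the real cycle? In other words, which Lefschetz thimbles of a Morsification make up $\bR^n$?
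\end{problem}

\subsection{Positive Morsifications}

We deform $g$ in the direction of a function which behaves on $\bR^n$ like the square of the distance to the origin.

\begin{definition}
Let $\rho$ be a real polynomial with zero $1$-jet at $0$ and with positive definite quadratic part. We call $g_s:=g+s\rho$ a \emph{positive Morsification} of $g$ if $g_s$ has $\mu$ distinct critical values in $B$ for all small enough $s\in\bC\setminus\{0\}$.
\end{definition}

The critical points of such a $g_s$ are non-degenerate, and the origin is one of them.

\begin{lemma}\label{l:exist}
Positive Morsifications exist.
\end{lemma}

\begin{proof}
Let $\cP$ be the space of complex polynomials of degree $\le5$ with zero $1$-jet at $0$. For small $q\in\cP$, the discriminant $\mathcal D(q)$ of the $\mu$ critical values of $g+q$, counted with multiplicities, is a holomorphic function of $q$.

One can prescribe the $1$-jets of $q$ at any two distinct non-zero points. By Sard's theorem, for almost all $q$ the critical points of $g+q$ outside the origin are therefore non-degenerate and have distinct non-zero values. The origin is non-degenerate for almost all $q$ too. Thus $\mathcal D\not\equiv0$.

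The real polynomials with positive definite quadratic part are Zariski dense in $\cP$. It suffices to choose among them some $\rho$ at which the initial form of $\mathcal D$ does not vanish.
\end{proof}

We denote by $z_0(s)=0,z_1(s),\ldots,z_{\mu-1}(s)$ the critical points of a positive Morsification, and by $c_0(s)=0,c_1(s),\ldots,c_{\mu-1}(s)$ its critical values. They are Puiseux series vanishing at $s=0$, and we fix their determinations on $\{\Re s>0\}$. The points $z_j(s)$ run along the \emph{Milnor set} $\{dg\wedge d\rho=0\}$.

\begin{lemma}\label{l:speed}
There is $a>1$ such that, for all small enough $\sigma>0$, all $|\theta|<\pi/2$ and all $j\ne0$,
\begin{equation}\label{eq:speed}
\frac{d}{d\theta}\arg c_j(\sigma e^{i\theta})\ge a .
\end{equation}
Moreover, $\arg(c_j-c_k)(\sigma e^{i\theta})$ is strictly increasing in $\theta$ for all $j\neq k$.
\end{lemma}

\begin{proof}
For a non-zero Puiseux series $c(s)$, the derivative $\frac{d}{d\theta}\arg c(\sigma e^{i\theta})=\Re(sc'(s)/c(s))$ tends to $\ord_s c$ as $\sigma\to0$, uniformly in $\theta$. This proves the second claim. Since $z_j(s)$ is a critical point of $g_s$, we have $c_j'(s)=\rho(z_j(s))\to0$. Hence $\ord_s c_j>1$, which proves the first claim.
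\end{proof}

\subsection{Only one thimble contributes}

We say that $s$ is \emph{regular} if the numbers $\Im c_j(s)$ are pairwise distinct. In this case the horizontal paths going to the right from the points $c_j(s)$ are disjoint. After joining their ends to the base point $\eta$, they define a distinguished basis $\delta_0(s),\ldots,\delta_{\mu-1}(s)$ of $H_{n-1}(F)$, up to order and signs.

\begin{theorem}\label{t:main}
Let $g$ be an admissible germ, and let $g_s$ be any positive Morsification of it. If $s$ is regular, and if $|s|$ and $|\arg s|$ are small enough, then
\[
\delta=\pm\,\delta_0(s).
\]
In particular, the real cycle belongs to a distinguished basis of vanishing cycles.
\end{theorem}

\begin{proof}
As long as $\Re s>0$, the critical values which contribute to $\delta$ must stay in the right half-plane. By Lemma \ref{l:speed} they turn faster than $s$, and we show that these two facts leave no room for a non-zero one.\footnote{This is a homological counterpart of the Phragm\'en-Lindel\"of argument in Watson's uniqueness theorem for asymptotic expansions in wide sectors.}

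\medskip
\noindent\emph{Step 1. The choices.}
Let $a$ be given by Lemma \ref{l:speed}, and fix $\theta_1$ with $\pi/(2a)<\theta_1<\pi/2$. Let $\rho_2$ be the quadratic part of $\rho$. Since $|\nabla g(x)|=O(|x|)$, we have
\[
\rho\bigl(x+\kappa\overline{\nabla g(x)}\bigr)=\rho_2(x)\,(1+O(\kappa+r))\quad\text{for }|x|\le r .
\]
We may thus fix $\kappa$ and $r$ in \eqref{eq:gamma} such that, for some $c>0$,
\begin{equation}\label{eq:positive}
\Re g_s(z)\ \ge\ \Re(s\rho(z))\ \ge\ c\,|s|\,|z|^2\qquad\text{for }z\in\Gamma,\ |\arg s|\le\theta_1 .
\end{equation}
Choose $0<\eta'<\eta/2$ such that $\Re g>\eta'$ on $\partial\Gamma$, and set
\[
X_s:=B\cap g_s^{-1}(D),\qquad X_s^{\pm}:=X_s\cap\{\pm\Re g_s\ge\eta'\}.
\]
Take $\sigma>0$ small enough for Lemma \ref{l:speed}, and such that the following hold for all $|s|\le\sigma$. The fibres of $g_s$ over $D$ are transversal to $\partial B$, the critical values lie in $\{|t|<\eta'\}$, and $(\Gamma,\partial\Gamma)\subset(X_s,X_s^+)$.

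Then $X_s$ is contractible, and the boundary map gives an isomorphism
\[
H_n(X_s,X_s^+)\cong H_{n-1}(X_s^+)\cong H_{n-1}(F)
\]
which sends $[\Gamma]$ to $\delta$. From now on $s=\sigma e^{i\theta}$ with $|\theta|\le\theta_1$. By Lemma \ref{l:speed}, all but finitely many of these $\theta$ are regular.

\medskip
\noindent\emph{Step 2. The half-plane condition.}
Let $\theta$ be regular. Let $\Delta_j^+$ and $\Delta_j^-$ be the Lefschetz thimbles over the horizontal segments from $c_j$ to the lines $\Re t=\eta'$ and $\Re t=-\eta'$, respectively. The $\Delta_j^+$ form a basis of $H_n(X_s,X_s^+)$, and their boundaries are the $\delta_j(s)$. Write
\[
[\Gamma]=\sum_j m_j(\theta)\,\Delta_j^+ .
\]
The intersection number $\Delta_j^+\cdot\Delta_k^-$ is $\pm1$ for $j=k$ and $0$ otherwise. Therefore $m_j(\theta)=\pm\,\Gamma\cdot\Delta_j^-$.

Suppose that $\Re c_j\le0$. Then $\Re g_s\le0$ on $\Delta_j^-$, so by \eqref{eq:positive} this thimble can meet $\Gamma$ only at the origin. If $j\ne0$, it does not contain the origin, because $\Im c_j\neq0$. If $j=0$, the intersection at the origin is transversal, because the Hessian of $\Re g_s$ is positive definite on $T_0\Gamma$ by \eqref{eq:positive}, and negative definite on $T_0\Delta_0^-$. We have proved:
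\begin{equation}\label{eq:half}
m_0(\theta)=\pm1,\qquad\text{and}\qquad \Re c_j>0\ \text{ whenever } j\ne0 \text{ and } m_j(\theta)\neq0 .
\end{equation}

\medskip
\noindent\emph{Step 3. Crossing a non-regular value.}
On an interval of regular values the thimbles vary continuously, so the $m_j$ are constant. At a non-regular value $\theta^*$, the Picard-Lefschetz formula changes $\Delta_j^+$ only by a combination of those $\Delta_k^+$ for which $c_k$ lies on the ray $c_j+\bR_{>0}$ at $\theta^*$. Consequently:
\begin{itemize}
\item[$(*)$] if $m_k\ne0$ on one side of $\theta^*$ and $m_k=0$ on the other, then there is $j$ such that $m_j\neq0$ on the first side and $c_k-c_j\in\bR_{>0}$ at $\theta^*$.
\end{itemize}

\medskip
\noindent\emph{Step 4. Rotation.}
Let $\theta_0$ be regular, with $|\theta_0|<\theta_1-\pi/(2a)$. Suppose that $m_j(\theta_0)\ne0$ for some $j\ne0$. Then $\Im c_j\neq0$ at $\theta_0$, and we first treat the case $\Im c_j>0$. For regular $\theta$ we set
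\[
A(\theta):=\max\{\arg c_j\ \mid\ j\neq0,\ m_j(\theta)\ne0\},
\]
whenever this set is not empty. By \eqref{eq:half}, these arguments lie in $(-\pi/2,\pi/2)$. We claim that $A(\theta)$ is defined for all regular $\theta\in[\theta_0,\theta_1]$, and that
\begin{equation}\label{eq:growth}
A(\theta)\ge A(\theta_0)+a(\theta-\theta_0).
\end{equation}

By \eqref{eq:speed}, the inequality propagates along intervals of regular values. Assume that it holds just before a non-regular $\theta^*$. Among the indices $k\ne0$ with $m_k\ne0$ just before $\theta^*$, choose one for which $\arg c_k$ is maximal at $\theta^*$. This maximum lies in $(0,\pi/2]$, hence $\Im c_k>0$.

If $m_k$ vanished just after $\theta^*$, then $(*)$ would give an index $j$ such that $m_j\neq0$ just before $\theta^*$, and such that $\Im c_j=\Im c_k$ and $\Re c_j<\Re c_k$ at $\theta^*$. Then $j\ne0$ and $\arg c_j>\arg c_k$, contrary to the choice of $k$. So $m_k$ remains non-zero, and \eqref{eq:growth} holds just after $\theta^*$. This proves the claim.

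Since $A(\theta_0)>0$ and $a(\theta_1-\theta_0)>\pi/2$, we get $A(\theta)>\pi/2$ for regular $\theta$ close to $\theta_1$. This contradicts \eqref{eq:half}. The case $\Im c_j<0$ is symmetric: one takes the minimum of the arguments and lets $\theta$ decrease to $-\theta_1$.

We conclude that $[\Gamma]=\pm\Delta_0^+$ at $\theta_0$. The last assertion of the theorem follows by Lemma \ref{l:exist}.
\end{proof}

\begin{corollary}\label{c:eigen}
Let $g$ be admissible and let $n$ be odd. If $M\delta=-\delta$, then $\mu=1$.
\end{corollary}

\begin{proof}
By Theorem \ref{t:main} we have $\delta=e_l$ for some distinguished basis $e_1,\ldots,e_\mu$ and some $l$. Since $n$ is odd, $M=s_1\cdots s_\mu$, where $s_j$ is the reflection in $e_j$. Write
\[
s_{l+1}\cdots s_\mu(\delta)=\delta+u,\qquad s_{l-1}\cdots s_1(\delta)=\delta+v,
\]
where $u$ is a combination of the $e_j$ with $j>l$, and $v$ is a combination of the $e_j$ with $j<l$. The equality $M\delta=-\delta$ reads $s_l(\delta+u)=-\delta-v$. Its left side belongs to $u+\bZ\delta$, hence $u=v=0$.

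The coefficient of $e_\mu$ in $u$ is $\pm\langle\delta,e_\mu\rangle$, if $l<\mu$. So this number vanishes and $s_\mu(\delta)=\delta$. By descending induction, $\langle\delta,e_j\rangle=0$ for all $j>l$. In the same way, $v=0$ gives $\langle\delta,e_j\rangle=0$ for all $j<l$. Thus $e_l$ is an isolated vertex of the Dynkin diagram. This diagram is connected by the theorem of Gabrielov and Lazzeri \cite{Ga,La}, and therefore $\mu=1$.
\end{proof}

\begin{example}
Let $g$ be a real germ with a local minimum and an isolated complex critical point. Then $g$ is admissible, and $\delta$ is the class of the real level $F\cap\bR^n$. By Theorem \ref{t:main}, this class is a vanishing cycle. The restriction on $\arg s$ cannot be dropped. For $x^4+sx^2+y^2$ with $s<0$ all three critical points are real, and all three contribute to $\delta$.
\end{example}

\section{The monodromy of the real cycle}

In this section $f$ is a real analytic germ in $n\ge2$ variables, of order $m\ge2$, with an isolated complex critical point, and $g=-if$.

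The boundary
\[
\Sigma:=\partial X=(B\cap\{|f|=\eta\})\cup(\partial B\cap\{|f|\le\eta\})
\]
is a topological $(2n-1)$-sphere, on which $f/|f|$ defines Milnor's open book \cite[\S 5]{Mi}. Its open subset $\Sigma^+:=\Sigma\cap\{\Im f>0\}$ retracts by deformation onto $F$. The set $S:=\Sigma\cap\bR^n$ is the boundary of the compact manifold with corners $X\cap\bR^n$, so it is an oriented $(n-1)$-cycle. It consists of the two real Milnor fibres $F_\pm:=B\cap\bR^n\cap\{f=\pm\eta\}$ and of a part contained in $\partial B$.

\begin{lemma}\label{l:push}
There are arbitrarily small isotopies of $S$, inside $\Sigma\cap\{\Im f\ge0\}$, to a cycle $S^+\subset\Sigma^+$ which represents $\delta$.
\end{lemma}

\begin{proof}
The vector field $t\mapsto i(\eta^2+t^2)$ on $D$ is tangent to $\partial D$ and points upwards along the real axis. Lift it by $f$ to a vector field $u$ on $X\setminus\{0\}$ which is tangent to $\partial B$. Let $S^+$ be the image of $S$ under its flow at a small positive time.

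The cycle $S$ and a small real sphere bound a compact region of $X\cap\bR^n\setminus\{0\}$, which the flow pushes into $\{\Im f>0\}$. So $S^+$ is homologous in $X\cap\{\Im f>0\}$ to the push-off of the small sphere along $u$. This is homotopic to the push-off $\partial\Gamma$ along $i\nabla f$, since $\Im df>0$ on all convex combinations of the two fields.
\end{proof}

\begin{corollary}\label{c:petrovskii}
If $\mu>1$, then for every prime $p$ at least one of the real Milnor fibres $F_+$, $F_-$ is non-zero in the homology with coefficients in $\bZ/p$ of the corresponding complex fibre, relative to its boundary.
\end{corollary}

\begin{proof}
By Lemma \ref{l:push}, the image of $\delta$ in $H_{n-1}(F,\partial F)$ is the sum of the transports of $[F_+]$ and $[F_-]$. Since $\mu>1$, the singularity is adjacent to $A_2$, so some two vanishing cycles have intersection number $\pm1$. The monodromy group is transitive on the vanishing cycles, up to sign \cite[\S 3.2]{AGV}. By Theorem \ref{t:main} there is thus a class $e$ with $\langle\delta,e\rangle=\pm1$, and the image of $\delta$ is not divisible by $p$.
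\end{proof}

\subsection{A slowly rotating vector field}

Given linear coordinates $z_1,\ldots,z_n$, we set $H_0:=\bC^n$ and, for $1\le k\le n$,
\[
H_k:=\{z_1=\cdots=z_k=0\},\qquad
\Pi_k:=H_{k-1}\cap\Bigl\{\frac{\partial f}{\partial z_{k+1}}=\cdots=\frac{\partial f}{\partial z_n}=0\Bigr\}.
\]
Thus $\Pi_k$ is the set where $df$ and $dz_k$ are collinear on $H_{k-1}$. We use Teissier's transversality theorem:

\smallskip
\noindent\cite{Te}
\emph{For a germ with an isolated critical point, and for all hyperplanes $H$ in a dense Zariski open set, the restriction to $H$ has an isolated critical point, and no branch of the polar curve relative to $H$ is tangent to $H$.}
\smallskip

Applying it repeatedly, we choose \emph{real} coordinates such that, for every $k$, the germ $f_{|H_{k-1}}$ has an isolated critical point, and $\Pi_k$ is a curve with no branch tangent to $H_k$.

\begin{lemma}\label{l:field}
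If $B$, and then $\eta$, are small enough, there is a smooth vector field $\nu$ on a neighbourhood of $\Sigma$ such that:
\begin{enumerate}
\item[(v1)] $df(\nu)=if$,
\item[(v2)] $\nu$ is tangent to $\partial B$ and to every $H_k$,
\item[(v3)] $0<d\arg z_k(\nu)<\frac1{m-1}$ on $H_{k-1}\setminus H_k$, for every $k$.
\end{enumerate}
\end{lemma}

This is an infinitesimal form of L\^e's carousel \cite{Le}. As for the Milnor vector fields studied in \cite[\S 4.1]{ART}, the only obstruction is the value of a proportionality coefficient on the set where the differentials are dependent.

\begin{proof}
The conditions are convex. By a partition of unity, it is enough to construct $\nu$ near each point $x\in\Sigma$. Let $k$ be the index such that $x\in H_{k-1}\setminus H_k$. We work in a neighbourhood of $x$ disjoint from $H_k$, and we always impose
\begin{equation}\label{eq:impose}
df(\nu)=if,\qquad dz_j(\nu)=\tfrac im\,z_j\quad\text{for }j<k .
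\end{equation}
It then remains to arrange the tangency to $\partial B$, and (v3) for the index $k$.

\medskip
\noindent\emph{Step 1. Points of $\partial B$.}
Let $V:=f^{-1}(0)\cap H_{k-1}\setminus H_k$, which is a complex manifold near $0$. We claim that $d|z|^2$ and $d\arg z_k$ are independent on $T_zV$ for all $z\in V$ close to $0$.

The first form does not vanish, by the conic structure. If the second is a real multiple of the first, then on the complex space $T_zV$ the form $dz_k/z_k$ is a purely imaginary multiple of $\sum\bar z_j\,dz_j$. Suppose that such points accumulate at $0$. By the Curve Selection Lemma \cite{Mi}, there is an analytic arc $z(u)=bu^p+\cdots$, $b\neq0$, consisting of such points for $u>0$. On $z'(u)$ the two forms are asymptotic to $(\ord z_k)/u$ and to $p|b|^2u^{2p-1}$, respectively. Both are positive, a contradiction which proves the claim.

So, for small $B$ and $x\in\partial B\cap f^{-1}(0)$, the map $(z_1,\ldots,z_{k-1},f,|z|^2,\arg z_k)$ is a real submersion at $x$. Near $x$ we can impose \eqref{eq:impose} together with $d|z|^2(\nu)=0$ and $d\arg z_k(\nu)=1/m$. For small $\eta$, the neighbourhoods obtained in this way cover $\Sigma\cap\partial B$.

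\medskip
\noindent\emph{Step 2. Interior points.}
Let $x\in\operatorname{int}B$ and $|f(x)|=\eta$. We take the neighbourhood inside $\operatorname{int}B$. If $x\notin\Pi_k$, then $(z_1,\ldots,z_k,f)$ is a submersion at $x$, and we impose \eqref{eq:impose} together with $dz_k(\nu)=\frac im z_k$.

If $x\in\Pi_k$, then $\partial f/\partial z_k(x)\ne0$, so we can still impose \eqref{eq:impose}. On $T_xH_{k-1}$ we have
\[
\frac{dz_k}{z_k}=\lambda(x)\,\frac{df}{f},\qquad\text{where }\ \lambda:=\frac{f}{z_k\,\partial f/\partial z_k}.
\]
Hence $d\arg z_k(\nu)=\Re\lambda(x)$ at $x$. Along a branch of $\Pi_k$ we have $df=(\partial f/\partial z_k)\,dz_k\not\equiv0$, and $\lambda$ tends to $\ord z_k/\ord f$. The branch is not tangent to $H_k$, so $\ord f\ge m\ord z_k$, and this limit lies in $(0,1/m]$.

For small $\eta$ we thus have $0<\Re\lambda(x)<1/(m-1)$ at all such points $x$. By continuity, (v3) holds near $x$.
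\end{proof}

\subsection{The Seifert form on the orbit of the real cycle}

By (v1) and (v2), the flow $\phi_\psi$ of $\nu$ is an isotopy of $\Sigma$ with $f\circ\phi_\psi=e^{i\psi}f$. So $\phi_{2\pi}$ induces the monodromy $M$ on $H_{n-1}(\Sigma^+)=H_{n-1}(F)$. Up to the usual conventions of sign and order, the Seifert form is
\[
L(u,v):=\lk(\phi_\pi u,v),
\]
where $\lk$ is the linking number in $\Sigma$.

\begin{proposition}\label{p:seifert}
One has $L(M^j\delta,\delta)=L(\delta,\delta)$ for all $j\ge0$ such that $2j+1<m$. If $n$ is even and $m\ge4$, then $\delta-M\delta$ is isotropic for the symmetric form $L+L^t$.
\end{proposition}

\begin{proof}
Let $x\in S$, say $x\in H_{k-1}\setminus H_k$. The number $z_k(x)$ is real and non-zero. By (v2) and (v3), the orbit of $x$ stays in $H_{k-1}\setminus H_k$, and $\arg z_k$ increases along it by less than $\pi$ during the time $(m-1)\pi$. Therefore
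\[
\phi_\psi(S)\cap S=\emptyset\qquad\text{for }0<\psi\le(m-1)\pi .
\]
By compactness, we may choose $S^+$ in Lemma \ref{l:push} such that $\phi_\psi(S^+)\cap S^+=\emptyset$ for all $\psi\in[\pi,(m-1)\pi]$. Then $\lk(\phi_\psi S^+,S^+)$ is constant on this interval. Its value at $\psi=(2j+1)\pi$ is $L(M^j\delta,\delta)$, which proves the first claim.

The linking number of $(n-1)$-cycles in $\Sigma$ is $(-1)^n$-symmetric and invariant under the flow. So $L$ is $M$-invariant, and
\[
L(\delta,M\delta)=\lk(\phi_\pi\delta,\phi_{2\pi}\delta)=\lk(\delta,\phi_\pi\delta)=(-1)^nL(\delta,\delta).
\]
If $n$ is even and $m\ge4$, the four numbers $L(\delta,\delta)$, $L(M\delta,M\delta)$, $L(\delta,M\delta)$ and $L(M\delta,\delta)$ are thus equal. Hence $L(\delta-M\delta,\delta-M\delta)=0$.
\end{proof}

\section{Critical points with singularity index at least $1/2$}

\begin{definition}
Let $f:(\bR^n,0)\to(\bR,0)$ be a $C^\infty$ germ with $df(0)=0$. Its \emph{singularity index} $\beta(f)$ is the infimum of the real numbers $b$ for which there is a neighbourhood $U$ of $0$ such that
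\[
I_f(\tau,\varphi)=O(\tau^{\,b-n/2})\quad\text{for all }\varphi\in C_c^\infty(U).
\]
\end{definition}

For analytic germs this is the index of \cite{Ar1}, \cite[\S 6]{AGV}. It is invariant under changes of coordinates. By the stationary phase expansion with parameters, it is also unchanged when one adds a non-degenerate quadratic form in new variables.

\begin{conjecture}[Arnold, cf.\ \cite{Ar1,Ar2}]\label{c:arnold}
If the critical point of $f$ is not simple, then $\beta(f)\ge\frac12$.
\end{conjecture}

\subsection{Reduction to isolated singularities}

We add terms of high degree to the phase, in the manner of L\^e and Iomdin.

\begin{lemma}\label{l:reduce}
Let $f$ be a $C^\infty$ germ with $df(0)=0$ and $\beta(f)<\frac12$. Then there is a real polynomial $p$ with the same $3$-jet as $f$ and with an isolated complex critical point at $0$, such that $\beta(p)<\frac12$.
\end{lemma}

\begin{proof}
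Fix $b$ with $\beta(f)<b<\frac12$. By the Banach-Steinhaus theorem, there are a closed ball $K$ at $0$ and constants $C$, $k$ such that
\begin{equation}\label{eq:BS}
|I_f(\tau,\varphi)|\le C\tau^{\,b-n/2}\|\varphi\|_{C^k}
\end{equation}
for all $\tau\ge1$ and all smooth $\varphi$ supported in $K$. Fix an even integer $d\ge\max(4,k)$ with $b+2k/d<\frac12$. Let $f_d$ be the Taylor polynomial of $f$ of degree $d$, and set
\[
p:=f_d+c\,|x|^d+x_1^{d+1}+\cdots+x_n^{d+1},
\]
where $c\in\bR$ is chosen below. The partial derivatives of $p$ have no common zero at infinity, so all the complex critical points of $p$ are isolated.

\medskip
\noindent\emph{Step 1. The choice of $c$.}
By Hironaka's theorem \cite{Hi}, there is a proper real analytic modification $\varpi:Y\to\bR^n$ with the following properties. It is an isomorphism outside $E:=\varpi^{-1}(0)$. At every point of $E$ there are centred coordinates $y$ in which $E=\{y_1\cdots y_l=0\}$, the ideal $(f_d,|x|^d)$ is generated by a monomial $u$ in $y_1,\ldots,y_l$, and both $|x|^2$ and the Jacobian of $\varpi$ are such monomials times units.

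Write $f_d=uu_1$ and $|x|^d=uu_2$, where $u_1$ and $u_2$ have no common zero. By Sard's theorem, choose $c$ such that $-c$ is a regular value of the globally defined ratio $u_1/u_2$ on every stratum of $E$.

Each $x_i$ is divisible by the square root of the monomial of $|x|^2$. Thus $p=uv$, where $v=u_1+cu_2$ along $E$. If $v\neq0$ at the centre of the chart, let $\xi:=y_1\partial/\partial y_1$. Otherwise, by the choice of $c$, there is $j>l$ such that $\partial v/\partial y_j\neq0$ at the centre, and we let $\xi:=\partial/\partial y_j$. In both cases, after shrinking the chart,
\begin{equation}\label{eq:xi}
\xi p=u\cdot(\text{unit}),\qquad |u|\ge\mathrm{const}\cdot|x|^d .
\end{equation}
Finitely many such charts cover $\varpi^{-1}(U)$, for some neighbourhood $U\subset K$ of $0$.

\medskip
\noindent\emph{Step 2. The estimate.}
Let $\varphi\in C_c^\infty(U)$. Define $R=R(\tau)$ by $\tau R^d=\tau^{1/d}$. Set $\chi_R:=\chi(|x|^2/R^2)$, where $\chi\in C_c^\infty(\bR)$ equals $1$ on $[-1,1]$.

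We compute $I_p(\tau,(1-\chi_R)\varphi)$ on $Y$, using a partition of unity and integrating by parts along $\xi$. The iterated $\xi$-derivatives of $\chi_R$ are bounded independently of $R$, and $\xi$ multiplies each monomial in $y_1,\ldots,y_l$ by a constant. By \eqref{eq:xi}, each integration by parts therefore gains a factor $O(1/(\tau|u|))$. This is $O(\tau^{-1/d})$ on the support of $1-\chi_R$. Hence this part of the integral is $O(\tau^{-\infty})$.

The other part is
\[
I_p(\tau,\chi_R\varphi)=I_f\bigl(\tau,e^{i\tau(p-f)}\chi_R\varphi\bigr).
\]
Since $p-f$ vanishes to order $d$, the derivatives of order $j\le k$ of $\tau(p-f)$ are $O(\tau^{1/d}R^{-j})$ on the support of $\chi_R$. As $R^{-1}\le\tau^{1/d}$, the new amplitude has $C^k$-norm $O(\tau^{2k/d})$. By \eqref{eq:BS} we get $\beta(p)\le b+2k/d<\frac12$.
\end{proof}

\subsection{Small index and definiteness}

Let $g$ have an isolated critical point in $2k+1\ge3$ variables. Let $H=H^{2k}(F;\bC)=\bigoplus_\lambda H_\lambda$ be the decomposition into generalised eigenspaces of the monodromy, and let $N$ be the logarithm of its unipotent part. We recall the following facts from \cite{St,Va2,SS}, in the form given in \cite[\S\S 10.5, 10.6]{He}.

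\begin{enumerate}
\item[(h1)] \emph{There are a filtration $\cF^p=\bigoplus_\lambda\cF^pH_\lambda$ and a real, non-degenerate, monodromy invariant bilinear form $Q$ which make $H_{\ne1}$ and $H_1$ into polarised mixed Hodge structures, of weights $w=2k$ and $w=2k+1$ respectively. The weight filtration $W$ is that of $N$, centred at $w$. On $H_{\neq1}$, the form $Q$ is dual to the intersection form, up to sign.}

\item[(h2)] \emph{Let $-1<\alpha\le0$, $\lambda=e^{-2\pi i\alpha}$, $p\le 2k$ and $A\in\cF^pH_\lambda$. Then there is a holomorphic form $\omega$ such that the section $t^\alpha\exp\bigl(-\frac{N\log t}{2\pi i}\bigr)A$ is obtained by applying $\partial_t^{2k-p}$ to the part of order $\alpha+2k-p$ in the expansion of $[\omega/dg]$.}
\end{enumerate}

From (h1) we need three standard consequences. First, $(\cF^p)^\perp=\cF^{w+1-p}$. Second, $\cF^p\cap\overline{\cF^p}\cap W_{2p-1}=0$. Third, $Q$ is definite on the real primitive classes of type $(k,k)$ in $\Gr^W_{2k}H_{\ne1}$. We also recall that $\ker N\subset W_w$ and $\ker N\cap\operatorname{im}N\subset W_{w-1}$.

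\begin{proposition}\label{p:definite}
Let $f$ be a real analytic germ in $2k+1\ge3$ variables with an isolated complex critical point. If $\beta(f)<\frac12$, then the intersection form is definite on the real span $V$ of the classes $M^j\delta$, $j\in\bZ$.
\end{proposition}

\begin{proof}
The integrals $I_f(\tau,\varphi)$ are $O(\tau^{-b})$ for some $b>k$. By \S\ref{ss:periods}, the periods of all holomorphic forms over $\delta$ contain only exponents greater than $k-1$. The same holds for the periods over $M^j\delta$, which are their analytic continuations. In (h2) with $p=k+1$, the relevant order is $\alpha+k-1\le k-1$. It follows that $V$ annihilates $\cF^{k+1}$.

We identify $V$ with a real subspace of $H$ by means of $Q$. It is invariant under the monodromy, so $V=V_1\oplus V_{\ne1}$, and both summands are stable under $N$. Since they are real and orthogonal to $\cF^{k+1}$, we get
\[
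V_1\subset\cF^{k+1}\cap\overline{\cF^{k+1}},\qquad V_{\ne1}\subset\cF^{k}\cap\overline{\cF^{k}} .
\]
Consequently $V_1\cap W_{2k+1}=0$ and $V_{\neq1}\cap W_{2k-1}=0$.

The first equality gives $V_1\cap\ker N=0$, and so $V_1=0$, since $N$ is nilpotent. The second gives $V\cap\ker N\cap\operatorname{im}N=0$, and so $NV=0$. Thus $V$ lies in $W_{2k}$ and injects into the real primitive classes of type $(k,k)$ in $\Gr^W_{2k}H_{\ne1}$, where $Q$ is definite.
\end{proof}

\subsection{Critical points of even corank}

\begin{theorem}\label{t:arnold}
Let $f:(\bR^n,0)\to(\bR,0)$ be a $C^\infty$ germ with $df(0)=0$. Assume that the kernel of its Hessian has positive even dimension, and that the cubic form $d^3f(0)$ vanishes on this kernel. Then $\beta(f)\ge\frac12$.
\end{theorem}

\begin{proof}
Suppose that $\beta(f)<\frac12$. The hypotheses involve only the $3$-jet. By Lemma \ref{l:reduce}, we may therefore assume that $f$ is a polynomial with an isolated complex critical point.

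By the splitting lemma, $f$ is analytically equivalent to the sum of a non-degenerate quadratic form and of a germ $f_0$ in the remaining variables. The germ $f_0$ depends on a positive even number of variables, has order at least $4$, and has an isolated complex critical point. Let $\delta$, $M$ and $L$ be its real cycle, its monodromy and its Seifert form.

The germ $G:=f_0+w^2$ depends on an odd number of variables, and $\beta(G)=\beta(f)<\frac12$. The Thom-Sebastiani isomorphism identifies the Milnor lattices of $f_0$ and $G$. Under this identification, the monodromy of $G$ is $M_G=-M$, and its intersection form is $\pm(L+L^t)$, see \cite{Sa} and \cite[\S\S 2.7, 2.8]{AGV}. The isomorphism is induced by the product of relative cycles, and the map $x\mapsto x+i\kappa\nabla G(x)$ in \eqref{eq:gamma} is a product map. Hence the real cycle of $G$ is $\pm\delta$.

By Proposition \ref{p:seifert}, the vector $\delta+M_G\delta$ is isotropic for the intersection form of $G$. By Proposition \ref{p:definite} it must vanish. Corollary \ref{c:eigen} now shows that $G$ has Milnor number $1$. This is impossible, since the Hessian of $G$ is degenerate.
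\end{proof}

\begin{example}
Let $n$ be even. Theorem \ref{t:arnold} applies to every smooth germ with zero $3$-jet, in particular to every quartic form, however indefinite or singular. For every $\varepsilon>0$ there are then amplitudes with arbitrarily small support for which $I_f(\tau,\varphi)$ is not $O(\tau^{-(n-1)/2-\varepsilon})$.

The bound in the theorem is attained in every dimension $n\ge2$. Indeed, the germ $x_1^4+x_2^4+x_3^2+\cdots+x_n^2$ has singularity index $\frac14+\frac14=\frac12$.
\end{example}

\begin{remark}\label{r:limits}
Theorem \ref{t:main} and Proposition \ref{p:definite} need no hypothesis on the corank. They show that, for a real germ with an isolated complex critical point in an odd number $n\ge3$ of variables, the inequality $\beta<\frac12$ forces the classes $M^j\delta$ to generate a definite root lattice. In odd corank, however, the relations of Proposition \ref{p:seifert} are also satisfied by the simple singularity $x^m$, and for $m=3$ they are empty. Our argument therefore leaves Conjecture \ref{c:arnold} undecided in these two cases.
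\end{remark}

\end{document}
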